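# Universal norms of de Rham representations over arbitrary deeply ramified fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coates and Greenberg asked in 1996 whether their description of the Kummer image of an abelian variety over a deeply ramified field extends to general $p$-adic representations. We prove that it does, for every de Rham representation and every deeply ramified field, up to a divisible group of corank at most the dimension of the representation. This bound is sharp. The error vanishes for the Kummer tower and for all $p$-adic Lie extensions of dimension at least 2. For every Galois extension we obtain an exact description.

## 1. Introduction

Let $K/\mathbb Q_p$ be finite, let $C$ be the completion of $\overline K$, and normalize $v(p)=1$. The representation $\mathbb Q_p(1)$ has Hodge–Tate weight $1$. Throughout, $L/K$ is an algebraic extension that is *deeply ramified*: the differents of its finite subextensions have unbounded valuation. Equivalently, $\hat L$ is perfectoid.

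Let $W$ be a de Rham representation of $G_K$ with a stable lattice $T$. Let $W_0$ be the smallest subrepresentation such that $W/W_0$ has all weights $\le0$, and put $T_0=T\cap W_0$. The Bloch–Kato group $H^1_e(L,W/T)$ is the union of the images of $H^1_e(K',W)$ for $K'\subset L$ finite over $K$. Since $W$ and $W_0$ have the same tangent space $D_{\rm dR}/\mathrm{Fil}^0$, it is the image of $H^1_e(L,W_0/T_0)$. Define

$$\Delta_L(W)=\frac{\operatorname{im}\big(H^1(L,W_0/T_0)\to H^1(L,W/T)\big)}{H^1_e(L,W/T)} .$$

Coates and Greenberg proved $\Delta_L(W)=0$ for Tate modules of abelian varieties. They asked for the analogue for general representations [CG, p. 131].

Dually, this is a question about universal norms. Put $V=W^*(1)$ and $S=T^*(1)$. Let $\mathrm{Fil}^1V$ be the largest subrepresentation with weights $\ge1$. Local duality and [BK, Prop. 3.8] identify the Pontryagin dual of $\Delta_L(W)$ as

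$$\Delta_L(W)^\vee=\varprojlim_{K'}H^1_g(K',S)\Big/\varprojlim_{K'}H^1(K',S\cap\mathrm{Fil}^1V),$$

where the limits are taken under corestriction.

### Previously known results

* For $L=K(\mu_{p^\infty})$, the group $\Delta_L(W)$ has finite corank. This conjecture of Nekovář was proved by Perrin-Riou [PR] for crystalline $W$ and unramified $K$, and by Berger [Be05] in general.
* Berger [Be26] recently extended this finiteness to all $L$ containing the cyclotomic extension or an unramified twist of it. He also allows infinite perfect residue fields, which we do not consider.
* For arbitrary $L$, Ponsinet [Po25] proved $\Delta_L(W)=0$ when the weights of $W$ are $\le1$.
* In [Po24] he treats weights $\le n$, provided $L$ is dense in $(B_{\rm dR}^+/t^n)^{G_L}$. As recalled there, this hypothesis fails for $n=2$ for every ramified $\mathbb Z_p$-extension (Berger) and for $K(p^{1/p^\infty})$ (Iovita–Zaharescu).

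### New results

**Theorem A.** For every deeply ramified $L/K$ and every de Rham representation $W$,
$$\Delta_L(W)\cong(\mathbb Q_p/\mathbb Z_p)^r\qquad\text{with } r\le\dim W_0 .$$

Let $\mathrm{tr}_L:L\to\mathbb Q_p$ be the normalized trace, equal to $[K':\mathbb Q_p]^{-1}\mathrm{Tr}_{K'/\mathbb Q_p}$ on each $K'$.

**Theorem B.** If $\mathrm{tr}_L$ is not continuous, then $\Delta_L(W)=0$. In particular, $\Delta_L(W)=0$ whenever $L$ contains a Galois extension of $K$ whose group is a $p$-adic Lie group of dimension $\ge2$.

**Theorem C.**

1. If $L/K$ is Galois, then $H^1_e(L,W/T)$ is the union of the images of the full groups $H^1(K',W_0)$. Consequently $\Delta_L(W_0)\cong\varinjlim_{K'}H^2(K',T_0)_{\rm tors}$.
2. If $L/K$ is a ramified $\mathbb Z_p$-extension and $W=W_0$, then $r=\dim V^{G_L}-\dim V^{G_{K'}}$ for all large finite $K'\subset L$.
3. If $L=K(\pi^{1/p^\infty})$ is generated by a compatible system of roots of a uniformizer $\pi$, then $\Delta_L(W)=0$.

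By C(2), the bound in Theorem A is attained for $W=\mathbb Q_p(2)^d$, $K\supset\mu_{2p}$ and $L=K(\mu_{p^\infty})$. The theorems also show that anticyclotomic towers behave like the cyclotomic one, as Büyükboduk expected (see [Po24, §1.2]). For non-Galois $L$ with continuous $\mathrm{tr}_L$, other than the Kummer tower, we bound $r$ but do not compute it.

### Method

Our method has a parallel in the work of Gao [Gao]. There, a non-Galois tower still carries a monodromy operator, a renormalized $d/du$ on the Breuil–Kisin ring, and Frobenius turns local information about this operator into global information.

Gao constructs the operator for the Kummer tower using locally analytic vectors. For general $L$ no Lie group is available. We instead renormalize $d/du$ at each finite level and pass to an ultraproduct, where it becomes a derivation $\partial$ whose constants form a perfectoid field. Universal norms give solutions of $\partial^ma=0$. Frobenius then shows that they form a finite-dimensional space.

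The Frobenius step uses the Fargues–Fontaine curve, which Ponsinet brought to this problem. The link between differentials and the topology of $\overline K\subset B_{\rm dR}^+$ goes back to Fontaine and Colmez [Co]. Ultrapowers of perfectoid fields were used for other purposes in [JK].

The group $\Delta_L(W)$ is a quotient of $\Delta_L(W_0)$, and $(W_0)_0=W_0$. So it suffices to prove the theorems when $W=W_0\neq0$, **which we assume from §4 on**.

## 2. The Frobenius step

Let $\Omega\supset C$ be complete and algebraically closed. Let $\mathbb U(\Omega)$ be the $\mathbb Q_p$-vector space of sequences $(a^{(j)})_{j\ge0}$ in $1+\mathfrak m_\Omega$ with $(a^{(j+1)})^p=a^{(j)}$. It is a Banach space with unit ball $\mathbb U^0(\Omega)=\{a:v(a^{(0)}-1)\ge2\}$. Put $\mathbb B(\Omega)=\mathbb U(\Omega)(-1)$. The map $a\mapsto\log a^{(0)}$ gives an exact sequence

$$0\to\mathbb Q_p\to\mathbb B(\Omega)\to\Omega(-1)\to0. \tag{2.1}$$

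Let $X$ be the Fargues–Fontaine curve of $\Omega^\flat$, and let $\infty$ be the point with residue field $\Omega$. We use three results of [FF].

* Sequence (2.1) is obtained by taking global sections of $0\to\mathcal O_X\to\mathcal O_X(\infty)\to\Omega(-1)\to0$. In particular $\mathbb B(C)=B_e\cap t^{-1}B^+_{\rm dR}$, where $B_e=B_{\rm cris}^{\varphi=1}$.
* Every vector bundle on $X$ is a sum of bundles $\mathcal O_X(\lambda)$. A bundle with no nonzero map to $\mathcal O_X$ therefore has all slopes $>0$.
* Suppose $\Omega$ is the completed algebraic closure of a perfectoid field $F$. Then the Harder–Narasimhan filtration of a $G_F$-equivariant bundle splits equivariantly [FF, Théorèmes 9.3.1 and 9.4.1].

Fix such an $F$. For a $p$-adic representation $W$ of $G_F$, (2.1) gives a connecting map
$$\delta_F:(W\otimes\Omega(-1))^{G_F}\to H^1(F,W).$$
A form $\phi\in W^*$ extends to a map $W\otimes\Omega(-1)\to\Omega(-1)$. Call an $F$-subspace $\mathfrak h\subset(W\otimes\Omega(-1))^{G_F}$ *generating* if no nonzero $\phi\in W^*$ vanishes on it.

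**Lemma 2.1.** If $\mathfrak h$ is generating, then $\delta_F(\mathfrak h)=H^1(F,W)$.

*Proof.* Let $\mathcal E\subset W\otimes\mathcal O_X(\infty)$ be the preimage of $\Omega\otimes_F\mathfrak h$. A nonzero map $\mathcal E\to\mathcal O_X$ would restrict on $W\otimes\mathcal O_X$ to a nonzero $\phi\in W^*$ vanishing on $\mathfrak h$. Hence $\mathcal E$ has positive slopes.

A class $c\in H^1(F,W)$ gives by pushout an equivariant extension of $\mathcal O_X$ by $\mathcal E$. Its subbundle $\mathcal E$ is a step of the Harder–Narasimhan filtration, so the extension splits. Thus $c$ dies in $H^1(F,H^0(X,\mathcal E))$. The exact sequence $0\to W\to H^0(X,\mathcal E)\to\Omega\otimes_F\mathfrak h\to0$ now gives $c\in\delta_F(\mathfrak h)$. ∎

**Proposition 2.2.** Let $\tau:F\to\mathbb Q_p$ be $\mathbb Q_p$-linear. For $1\le j\le N$, let $\mathfrak g_j$ be a generating subspace for a representation $W_j$, and let $\lambda_j:\mathfrak g_j\to F$ be $F$-linear. Suppose that each $\tau\lambda_j$ vanishes on $\mathfrak g_j\cap\ker\delta_F$, and that some $\tau\lambda_j$ is nonzero. Then there are $\phi_j\in W_j^*$ and $0\ne\omega\in\Omega(-1)$ with
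$$\phi_j(x)=\lambda_j(x)\,\omega\qquad(1\le j\le N,\ x\in\mathfrak g_j).$$

*Proof.* Let $\lambda=\sum\lambda_j$ on the generating space $\bigoplus\mathfrak g_j$. By Lemma 2.1, $\tau\lambda=\mu\circ\delta_F$ for a nonzero linear form $\mu$ on $H^1(F,\bigoplus W_j)$. Since $\mu$ kills $\delta_F(\ker\lambda)$, the same lemma shows that $\ker\lambda$ is not generating.

Choose a nonzero $\phi=(\phi_j)$ vanishing on $\ker\lambda$. Then $\phi=\lambda\cdot\omega$ on $\bigoplus\mathfrak g_j$ for some $\omega$. We have $\omega\neq0$ because $\bigoplus\mathfrak g_j$ is generating. ∎

## 3. A monodromy operator for an arbitrary tower

Write $L=\bigcup K_n$, where $K=K_1\subset K_2\subset\cdots$ are finite extensions and no step has a proper intermediate field. We use the following notation.

* $\mathcal O_n$ is the ring of integers of $K_n$, with uniformizer $\varpi_n$.
* $R_n$ is the ring of Witt vectors of the residue field, with Frobenius $\sigma$.
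* $E_n\in R_n[u]$ is the Eisenstein polynomial of $\varpi_n$, of degree $e_n$.
* $\mathfrak d_n=(E_n'(\varpi_n))$ is the absolute different, and $k_n=\lceil v(\mathfrak d_n)\rceil$. Thus $k_n\to\infty$.
* $\mathrm{Tr}_n=\mathrm{Tr}_{K_n/\mathbb Q_p}$.

Since $1,\varpi_n,\dots,\varpi_n^{e_n-1}$ is an $R_n$-basis of $\mathcal O_n$, we have $E_n'\in p^{k_n-1}R_n[u]$. Also

$$\mathrm{Tr}_n(\mathcal O_n)=p^{\lfloor v(\mathfrak d_n)\rfloor}\mathbb Z_p. \tag{3.1}$$

As $\hat L$ is perfectoid, the kernel of $\theta:A_{\inf}\to\mathcal O_C$ has a $G_L$-invariant generator $\xi$. Choose compatible $p$-power roots of $\varpi_n$, defining $\varpi_n^\flat$. Then $\xi_n=E_n([\varpi_n^\flat])$ is another generator. Put
$$\gamma_n=\theta(\xi_n/\xi)\in\mathcal O_C^\times .$$
The Banach algebra $B_h=B_{\rm dR}^+/t^h$ has unit ball $A_h=A_{\inf}/\xi^h$, and it contains $\overline K$.

Define a $\mathbb Q_p$-linear map $\partial_n:K_n\to K_n$, preserving $\mathcal O_n$, by
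$$\partial_n\big(f(\varpi_n)\big)=p^{k_n}\,\frac{f'(\varpi_n)}{E_n'(\varpi_n)}\qquad(f\in R_n[1/p][u],\ \deg f<e_n).$$

**Lemma 3.1.** Suppose $k_n\geq 1$.

(a) The defining formula holds modulo $p^{k_n}$ for $f\in R_n[u]$ of any degree. Hence $\partial_n$ is a derivation of $\mathcal O_n/p^{k_n}$.

(b) $\mathrm{Tr}_n\circ\partial_n=0$.

(c) For $x\in\mathcal O_n$ and $h\ge1$, we have in $B_h$
$$(h-1)!\,(-p^{k_n})^{h-1}\,x\equiv\partial_n^{h-1}(x)\,\xi_n^{h-1}\pmod{p^{k_n-1}A_h}.$$

*Proof.* Drop the index $n$. If $f=r+qE$, then $f'(\varpi)=r'(\varpi)+q(\varpi)E'(\varpi)$. This gives (a). Part (b) follows from Euler's formula $\mathrm{Tr}_{K_n/R[1/p]}(\varpi^j/E'(\varpi))=0$ for $0\le j\le e-2$.

For (c), Hensel's lemma embeds $K_n$ in $R[1/p][u]/E^h$. The map $u\mapsto[\varpi^\flat]$ carries this embedding to the canonical one in $B_h$. Write the image of $x$ as
$$Z=\sum_{j<h}\frac{f_jE^j}{j!\,(-p^k)^j},\qquad\deg f_j<e .$$
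Put $y_j=f_j(\varpi)$, so that $y_0=x$. Write $f_jE'=r_j+q_jE$ with $r_j,q_j$ of degree $<e$.

A derivation kills separable algebraic elements, so $Z'\equiv0\pmod{E^{h-1}}$. Comparing coefficients of $E^j$ gives $r_{j+1}=p^k(f_j'+jq_j)$ for $j\le h-2$. Evaluating at $\varpi$,
$$y_{j+1}=\partial_n y_j+j\,q_j(\varpi)\,p^k/E'(\varpi).$$
If $y_j$ is integral, then so is $f_j$, and therefore $q_j\in p^{k-1}R[u]$. By induction, every $f_j$ is integral and $y_j\equiv\partial_n^jx\pmod{p^{k-1}}$.

Now multiply $Z$ by $(h-1)!(-p^k)^{h-1}$. The terms with $j<h-1$ become divisible by $p^k$, and the last term maps to $y_{h-1}\xi_n^{h-1}$. ∎

Fix a nonprincipal ultrafilter $\mathcal U$ on the indices. "Almost all $n$" refers to $\mathcal U$. For a Banach space $B$, let $B^{\mathcal U}$ be the space of bounded sequences modulo those tending to $0$ along $\mathcal U$. This functor preserves short exact sequences of Banach spaces and is the identity on finite-dimensional $\mathbb Q_p$-spaces. The field $C^{\mathcal U}$ is complete and algebraically closed.

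Let $\mathcal K\subset C^{\mathcal U}$ be the complete subfield represented by sequences with $x_n\in K_n$. It contains $\hat L$. Define
$$\partial x=(\partial_nx_n)_n,\qquad \tau(x)=\lim_{\mathcal U}p^{-k_n}\mathrm{Tr}_n(x_n)\in\mathbb Q_p .$$
By Lemma 3.1 and (3.1), $\partial$ is a continuous $\mathbb Q_p$-linear derivation of $\mathcal K$, and $\tau$ is a nonzero continuous linear form with $\tau\circ\partial=0$. Put $F=\ker\partial$.

**Proposition 3.2.**

(a) $F$ is a perfectoid field, and $F\cap C=\hat L$.

(b) The element $\gamma=(\gamma_n)_n\in C^{\mathcal U}$ lies in $F^\times$.

*Proof.* (a) The derivation $\partial$ kills the algebraic extension $L$ of $\mathbb Q_p$. So $F$ is a closed subfield containing $\hat L$, and its valuation is not discrete. It is fixed by $G_L$, whence $F\cap C=\hat L$.

We must show that every $x\in F$ with $|x|\le1$ is a $p$-th power modulo $p$. Either $x$ has representatives $x_n\in\mathcal O_n$, or $|x|=1$ and $x^{-1}$ has such representatives. So we may assume that $x_n=\sum_{j<e_n}c_{j,n}\varpi_n^j$ with $c_{j,n}\in R_n$. Put
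$$y_n=\sum_{p\mid j,\ c_{j,n}\in R_n^\times}\sigma^{-1}(c_{j,n})\,\varpi_n^{j/p}.$$
Fix $m\ge1$. Since $\partial x=0$, for almost all $n$ every $jc_{j,n}$ is divisible by $p^m$. For these $n$, we have $p^m\mid j$ whenever $c_{j,n}$ is a unit. Hence $y_n^p\equiv x_n\pmod p$ and $\partial_ny_n\in p^{m-1}\mathcal O_n$. Thus $y=(y_n)$ lies in $F$, and $y^p\equiv x\pmod p$.

(b) Fix $m$ with $k_m>3$. If $y\in A_{\inf}$ and $\theta(y)=\varpi_m$, Taylor's formula gives
$$\theta(E_m(y)/\xi)\equiv\gamma_m\pmod{p^{k_m-1}}. \tag{3.2}$$
Taking $y=g[\varpi_m^\flat]$ for $g\in G_L$ shows that $\gamma_m$ is $G_L$-invariant modulo $p^{k_m-1}$. By Ax's theorem [Ax], whose loss in valuation is $p/(p-1)^2\le 2$, there is $\gamma_m'\in L$ with $v(\gamma_m-\gamma_m')\ge k_m-3$.

For $n\ge m$, write $\varpi_m=f(\varpi_n)$ and $E_m\circ f=E_nq_n$ with $f,q_n\in R_n[u]$. Taking $y=f([\varpi_n^\flat])$ in (3.2) gives $\gamma_nq_n(\varpi_n)\equiv\gamma_m\pmod{p^{k_m-1}}$. Moreover
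$$E_nq_n'=(E_m'\circ f)f'-E_n'q_n\equiv0\pmod{p^{k_m-1}}.$$
Since $E_n$ is monic, $q_n'\equiv0\pmod{p^{k_m-1}}$. By Lemma 3.1(a), the element $s_m=(q_n(\varpi_n))_n\in\mathcal K$ therefore satisfies
$$|s_m|=1,\qquad v(\partial s_m)\ge k_m-1,\qquad v(\gamma-\gamma'_m/s_m)\ge k_m-3 .$$
Letting $m\to\infty$ gives $\gamma\in\mathcal K$ and $\partial\gamma=0$. ∎

Let $\Omega\subset C^{\mathcal U}$ be the completed algebraic closure of $F$. Representations of $G_K$ become representations of $G_F$ through the restriction map $G_F\to G_L$.

## 4. The differential equation

Recall that $W=W_0$. Let $H\geq1$ be an upper bound for its weights, and put
$$Y=W\otimes(B_e\cap t^{-H}B_{\rm dR}^+),\qquad Q=W\otimes(t^{-H}B_{\rm dR}^+/B_{\rm dR}^+).$$
The fundamental sequence $0\to W\to Y\to Q\to0$ is an exact sequence of Banach representations. It contains the tensor product of $W$ with (2.1) for $C$.

Choose a $G_K$-stable open bounded lattice $Y^0\subset Y$ with $Y^0\cap W=T$, and let $Q^0$ be its image in $Q$. The exact sequence of discrete modules $0\to W/T\to Y/Y^0\to Q/Q^0\to0$ gives connecting maps
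$$\bar\delta_n:(Q/Q^0)^{G_{K_n}}\to H^1(K_n,W/T),$$
and similarly $\bar\delta_L$. They commute with restriction and corestriction. By the definition of the Bloch–Kato exponential, $H^1_e(K_n,W/T)=\bar\delta_n(Q^{G_{K_n}})$.

Choose $d_1,\dots,d_s\in D_{\rm dR}(W)$ lifting a homogeneous basis of $\bigoplus_{h\ge1}\mathrm{gr}^{-h}D_{\rm dR}(W)$, with $d_i$ in degree $-h_i$. View $d_i$ in $Q^{G_K}$, and put
$$w_i=\xi^{h_i-1}d_i\in(W\otimes C(-1))^{G_L}\subset Q .$$
Up to the twist by $-1$, the $w_i$ form a $C$-basis of the positive-weight part of $W\otimes C$. The smallest subspace $W'\subset W$ such that $W'\otimes C$ contains this part is $G_K$-stable, and $W/W'$ has weights $\le0$. So $W'=W$. Hence
$$\mathfrak g=\bigoplus\hat Lw_i\qquad\text{and}\qquad\mathfrak g_F=\bigoplus Fw_i$$
are generating over $\hat L$ and $F$ respectively.

A *test sequence* is a sequence of characters $\chi_n:H^1(K_n,W/T)\to\mathbb Q_p/\mathbb Z_p$ vanishing on $H^1_e(K_n,W/T)$. No compatibility in $n$ is required. We attach to it elements $a_1,\dots,a_s\in\mathcal K$ as follows.

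Choose $c$ with $p^c\mathcal O_Cw_i\subset Q^0$ for all $i$. Since $\bigcap G_{K_n}=G_L$, there is a nondecreasing sequence of integers $N_n\ge-c$ tending to infinity such that
$$p^{-N_n}\mathcal O_C\,(g-1)w_i\subset Q^0\qquad(g\in G_{K_n}). \tag{4.1}$$
Then $x\mapsto\chi_n\bar\delta_n(xw_i)$ is a character of $p^{-N_n}\mathcal O_n/p^c\mathcal O_n$. By trace duality there is $b_{i,n}\in p^{-c-k_n}\mathcal O_n$ with

$$\chi_n\bar\delta_n(xw_i)=\mathrm{Tr}_n(b_{i,n}x)\bmod\mathbb Z_p\qquad(x\in p^{-N_n}\mathcal O_n). \tag{4.2}$$

Two choices of $b_{i,n}$ agree modulo $p^{N_n-k_n}$. So
$$a_i=(p^{k_n}b_{i,n})_n\in\mathcal K$$
is well defined and independent of the choice of $(N_n)$. Formula (4.2) gives the following criterion.

> $(*)$ Let $x_i=(x_{i,n})_n\in\mathcal K$. Suppose that for each $j$ we have $\chi_n\bar\delta_n(p^{-j}\sum_ix_{i,n}w_i)=0$ for almost all $n$. Then $\tau(\sum_i a_ix_i)=0$.

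**Proposition 4.1.** For every test sequence:

(a) $\partial^{h_i-1}a_i=0$.

(b) If $\tau(F)\ne0$, then all $a_i$ lie in $F$. If $\tau(F)=0$, then $\tau(a_iF)=0$ for all $i$.

(c) If $x=\sum x_iw_i\in\mathfrak g_F$ and $\delta_F(x)=0$, then $\tau(\sum a_ix_i)=0$.

*Proof.* (a) Put $h=h_i$. Let $z=(z_n)\in\mathcal K$, and represent $\gamma^{h-1}\partial^{h-1}z\in\mathcal K$ by elements $x_n\in K_n$. Apply the continuous map $B_h\to Q$, $b\mapsto bd_i$, to Lemma 3.1(c). We find that
$$x_nw_i-(h-1)!\,(-p^{k_n})^{h-1}z_nd_i\longrightarrow0$$
in $Q$ along $\mathcal U$. The second term lies in the vector space $Q^{G_{K_n}}$, which $\chi_n\bar\delta_n$ kills. By $(*)$,
$$\tau(a_i\gamma^{h-1}\partial^{h-1}z)=0.$$
Since $\tau\partial=0$ and $\partial\gamma=0$, integration by parts gives $\tau(z\gamma^{h-1}\partial^{h-1}a_i)=0$ for all $z$. As $\mathcal K$ is a field and $\tau\ne0$, this proves (a).

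(b) Suppose $a_i\notin F$. By (a), there is a largest $m\ge1$ with $\partial^ma_i\ne0$. Then $y=\partial^{m-1}a_i/\partial^ma_i$ satisfies $\partial y=1$. By induction on $l$, the kernel of $\partial^l$ is contained in $F[y]$. Thus $a_i\in F[y]$, and $F[y]\subset\partial\mathcal K\subset\ker\tau$. So $\tau(F)=\tau(a_iF)=0$. Both assertions follow.

(c) A sequence in $\mathbb U^0(C)$ defines, coordinate by coordinate, an element of $\mathbb U^0(C^{\mathcal U})$. Null sequences map into $\bigcap_m p^m\mathbb U^0(C^{\mathcal U})=0$. We obtain a linear map $\mathbb B(C)^{\mathcal U}\to\mathbb B(C^{\mathcal U})$ compatible with (2.1). It is an isomorphism by the five lemma.

This isomorphism is equivariant for the termwise action of $\mathbf G=\prod_nG_{K_n}$. The group $\mathbf G$ fixes $\mathcal K$, so it acts on $\Omega$ through $G_F$. An element $(g_n)$ acts on $\overline K$ and on $W$ as $\lim_{\mathcal U}g_n\in G_L$.

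Since $\delta_F(x)=0$, the element $x$ has a $G_F$-invariant lift in $W\otimes\mathbb B(\Omega)$. It therefore has a $\mathbf G$-invariant lift $(\tilde x_n)\in(W\otimes\mathbb B(C))^{\mathcal U}\subset Y^{\mathcal U}$. Invariance under every sequence $(g_n)$ implies
$$\lim_{\mathcal U}\ \sup_{g\in G_{K_n}}\|g\tilde x_n-\tilde x_n\|=0 .$$
So for fixed $j$ and almost all $n$, the class of $p^{-j}\tilde x_n$ in $Y/Y^0$ is a $G_{K_n}$-invariant lift of $p^{-j}\sum_i x_{i,n}w_i \bmod Q^0$. Hence $\bar\delta_n$ kills the latter element, and $(*)$ applies. ∎

## 5. Proof of Theorem A

Write $\Delta=\Delta_L(W)=H^1(L,W/T)/H^1_e(L,W/T)$. By tilting, $G_L$ has $p$-cohomological dimension $\le1$. So $H^1(L,W)\to H^1(L,W/T)$ is surjective. By Lemma 2.1 over $\hat L$, the map $\bar\delta_L:\mathfrak g\to H^1(L,W/T)$ is also surjective. In particular, $\Delta$ is divisible.

For $\chi\in\Delta^\vee$, the map $\chi\bar\delta_L:\mathfrak g\to\mathbb Q_p/\mathbb Z_p$ lifts uniquely to a $\mathbb Q_p$-linear form $\nu_\chi:\mathfrak g\to\mathbb Q_p$. This form is continuous, since $\bar\delta_L$ kills $\mathfrak g\cap Q^0$. The map $\chi\mapsto\nu_\chi$ is $\mathbb Z_p$-linear and injective.

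The characters $\chi_n=\chi\circ\mathrm{res}$ form a test sequence. For it, we can define $b_{i,n}$ by

$$\nu_\chi(xw_i)=\mathrm{Tr}_n(b_{i,n}x)\qquad(x\in K_n). \tag{5.1}$$

Then $\nu_\chi(xw_i)=\tau(a_ix)$ for $x\in L$, and by continuity for $x\in\hat L$.

We may assume $\Delta\ne0$. Applying Proposition 4.1(b) to a nonzero $\chi$ gives $\tau(F)\neq0$. Thus every test sequence has all $a_i\in F$, and defines an $F$-linear form
$$\lambda:\mathfrak g_F\to F,\qquad \sum x_iw_i\mapsto\sum a_ix_i .$$
By Proposition 4.1(c), $\tau\lambda$ vanishes on $\mathfrak g_F\cap\ker\delta_F$.

Take $N\geq1$ linearly independent elements of $\Delta^\vee$. Their forms $\lambda_1,\dots,\lambda_N$ are $\mathbb Q_p$-linearly independent, because the restrictions $\tau\lambda_j|_{\mathfrak g}$ are. Proposition 2.2 gives $\phi_1,\dots,\phi_N\in W^*$ and $\omega\ne0$ with $\phi_j=\lambda_j\omega$ on $\mathfrak g_F$. The $\phi_j$ are then linearly independent, so $N\le\dim W$. ∎

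## 6. Proof of Theorem B

**Lemma 6.1.** We have $k_n-k_{n-1}\le3$.

*Proof.* We bound the valuation of the different of $K_n/K_{n-1}$. For a tame step it is less than $1$. Otherwise, since there is no intermediate field, the step is totally ramified of degree a power $q$ of $p$. Let $f=\sum c_ju^j$ be the minimal polynomial of $\varpi=\varpi_n$ over $K_{n-1}$.

For each $l$, the set $\{g\in G_{K_{n-1}}:v(g\varpi-\varpi)\ge l\}$ is a subgroup containing $G_{K_n}$. Hence all nonzero roots of the monic polynomial $\varpi^{-q}f(\varpi(1+u))$ have the same valuation $\eta$. Its coefficient of $u^{q/p}$ therefore has valuation at least $(q-q/p)\eta$.

That coefficient equals $\sum_{j\ge q/p}c_j\binom{j}{q/p}\varpi^{j-q}$. The nonzero terms have distinct valuations, and the term $j=q$ has valuation $1$. So $(q-q/p)\eta\le1$. The different thus has valuation
$$(q-1)(\eta+v(\varpi))\le \frac p{p-1}+1\le3. \qquad ∎$$

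**Proposition 6.2.** Suppose $\Delta\ne0$. Then $\mathrm{tr}_L$ is continuous. Moreover, for each $\chi\in\Delta^\vee$ there are $\alpha_i\in\hat L$ with
$$\nu_\chi(xw_i)=\mathrm{tr}_L(\alpha_ix)\qquad(x\in\hat L).$$

*Proof.* Fix $\chi$ and $i$ with $\nu_\chi(\hat Lw_i)\ne0$. Write $b_n=b_{i,n}$ as in (5.1). These elements do not depend on $\mathcal U$, and $\mathrm{Tr}_{K_n/K_{n-1}}b_n=b_{n-1}$.

We have $v(b_n)+k_n\ge-c$. Applying (3.1) and (5.1) to a fixed $x\in L$ with $\nu_\chi(xw_i)\neq0$ shows that $v(b_n)+k_n$ is also bounded above for large $n$. By Lemma 6.1, the ratios $\rho_n=b_n/b_{n-1}$ have bounded valuation.

Consider a second test sequence, $\chi_n'=\chi_{n-1}\circ\mathrm{cor}_{K_n/K_{n-1}}$. For $x\in p^{-N_{n-1}}\mathcal O_n$, (4.1) gives
$$\chi_n'\bar\delta_n(xw_i)=\chi_{n-1}\bar\delta_{n-1}\big(\mathrm{Tr}_{K_n/K_{n-1}}(x)\,w_i\big)=\mathrm{Tr}_n(b_{n-1}x)\bmod\mathbb Z_p .$$
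So its $i$-th coefficient is $a_i'=(p^{k_n}b_{n-1})_n$.

Apply Proposition 2.2 to the forms $\lambda,\lambda'$ of the two test sequences. We get $\phi,\phi'\in W^*$ with $\phi(w_i)=a_i\omega$ and $\phi'(w_i)=a_i'\omega$. Both values lie in $C(-1)$. Hence
$$(\rho_n)_n=a_i/a_i'\in C\cap F=\hat L .$$
In other words, $\rho_n$ converges along $\mathcal U$ to an element of $\hat L$.

Given $\epsilon>0$, we can therefore choose $\rho\in L$ with $|\rho_n-\rho|\le\epsilon$ and $\rho\in K_{n-1}$ for almost all $n$. The trace of $\rho_n$ to $K_{n-1}$ is $1$, and traces do not increase absolute values. So $|1-[K_n:K_{n-1}]\rho|\le\epsilon$. It follows that
$$[K_n:K_{n-1}]\,\rho_n\longrightarrow1$$
along $\mathcal U$. Since $\mathcal U$ is arbitrary, this convergence holds in the ordinary sense.

By the ultrametric inequality, $[K_n:\mathbb Q_p]\,b_n$ converges to some $\alpha_i\in\hat L^\times$. In particular $v([K_n:\mathbb Q_p])-k_n$ is bounded, so $\mathrm{tr}_L$ is continuous by (3.1). Passing to the limit in (5.1) gives the formula. When $\nu_\chi(\hat Lw_i)=0$, take $\alpha_i=0$. ∎

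The next lemma completes the proof of Theorem B.

**Lemma 6.3.** Suppose $\mathrm{tr}_L$ is continuous. Let $L'/K$ be a Galois subextension of $L$ whose group is a $p$-adic Lie group of dimension $d$. Then $d\le1$.

*Proof.* Let $L'_m$ be the fixed field of the $m$-th step of a Lie filtration. Then $v([L'_m:\mathbb Q_p])=dm+O(1)$. By Sen's theorem [Sen], applied to the inertia subgroup, the upper ramification breaks of $L'_m/K$ are at most $m\,e(K/\mathbb Q_p)+O(1)$. Hence the different of $L'_m$ has valuation at most $m+O(1)$. By (3.1) for $L'_m$, continuity of $\mathrm{tr}_L$ forces $dm\le m+O(1)$. ∎

## 7. Proof of Theorem C

### Part (1)

We may assume $\Delta\ne0$. Then $M=\Delta^\vee\otimes\mathbb Q_p$ is a finite-dimensional continuous representation of $\mathrm{Gal}(L/K)$.

We claim that no open subgroup fixes a nonzero $\chi\in\Delta^\vee$. Suppose $G_{K'}$ fixes $\chi$, and choose $i$ with $\alpha_i\ne0$ in Proposition 6.2. The line $\hat Lw_i$ is $G_K$-stable. The vector $w=\alpha_i^{-1}w_i$ is its unique element satisfying $\nu_\chi(xw)=\mathrm{tr}_L(x)$ for all $x\in\hat L$.

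Both $\nu_\chi$ and $\mathrm{tr}_L$ are $G_{K'}$-invariant, so $w\in Q^{G_{K'}}$. Then $\bar\delta_L(\mathbb Q_pw)\subset H^1_e(L,W/T)$, which gives $\nu_\chi(w)=0$. This contradicts $\nu_\chi(w)=1$ and proves the claim.

By Lemma 6.3, the image of $\mathrm{Gal}(L/K)$ in $\mathrm{GL}(M)$ has dimension $\le1$. So for large $K'$, the image of $\mathrm{Gal}(L/K')$ is topologically generated by one element $g$. By the claim, $g-1$ is injective on $M$, hence bijective. Thus $\Delta^{\mathrm{Gal}(L/K')}$ is finite.

The image of $H^1(K',W)$ in this finite group is divisible, hence zero. This proves the description of $H^1_e(L,W/T)$. The formula for $\Delta$ follows, because $H^1(K',W)\to H^1(K',W/T)$ has cokernel $H^2(K',T)_{\rm tors}$. ∎

### Part (2)

Let $g$ be a topological generator of $\mathrm{Gal}(L/K)$, let $L_m$ be the layer of degree $p^m$, and put $S'=S^{G_L}$. By part (1) and duality, $\Delta^\vee=\varprojlim H^1(L_m,S)_{\rm tors}$. Inflation–restriction gives exact sequences
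$$0\to\big(S'/(g^{p^m}-1)S'\big)_{\rm tors}\to H^1(L_m,S)_{\rm tors}\to H^1(L,S)_{\rm tors}.$$
The last group is finite. For large $m$ the transition maps on it are multiplication by $p$, so its inverse limit vanishes. On the first group the transition maps are the natural projections. Therefore
$$\Delta^\vee=S'\cap\bigcap_m(g^{p^m}-1)V^{G_L}.$$
This module has rank $\dim V^{G_L}-\dim V^{G_{L_m}}$ for large $m$. ∎

### Part (3)

Suppose $\Delta\ne0$, so that $\mathrm{tr}_L$ is continuous. Let $K_0\subset K$ be the maximal unramified subfield and $E$ the minimal polynomial of $\pi$ over $K_0$. Put $u=[\pi^\flat]$ and take $\xi=E(u)$. Then $C(-1)^{G_L}=\hat L\xi^{-1}$. Define
$$\lambda_0:\hat L\xi^{-1}\to\hat L,\qquad x\xi^{-1}\mapsto \frac{x}{\pi E'(\pi)} .$$

*Claim.* For the trivial representation, $\mathrm{tr}_L\circ\lambda_0$ vanishes on $\ker\delta_{\hat L}$.

An element $x\xi^{-1}$ of this kernel is the polar part of some $f\in\mathbb B(C)^{G_L}$. This $f$ is a Frobenius-invariant meromorphic function with at most simple poles at the zeros of $t$. Choose an interval $I=[\beta,p\beta]$ with rational endpoints and with $v(\pi)$ in its interior. On the annulus $v(u)\in I$, the function $t/\xi$ is a unit. So $\xi f$ is a $G_L$-invariant element of the period ring of that annulus.

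The invariant subring is the completion of $K_0[u^{\pm1/p^\infty}]$ for the two boundary Gauss norms (cf. [Gao, §2.3]). Hence
$$\xi f=\sum_{j\in\mathbb Z[1/p]}c_ju^j,\qquad x=\sum_j c_j\pi^j,\qquad c_j\in K_0 .$$
Put $P(u)=\sum_{j\in\mathbb Z}c_ju^j$. On each boundary circle, the expansion of $1/E(u)$ involves only integer powers of $u$. So $f$ and $P/E$ have the same constant term there. Since $\varphi f=f$, these two constant terms are $\kappa$ and $\sigma(\kappa)$ for some $\kappa\in K_0$. The residue theorem for $(P/E)\,du/u$ gives
$$\sigma(\kappa)-\kappa=\mathrm{Tr}_{K/K_0}\frac{P(\pi)}{\pi E'(\pi)} .$$
The left side has trace zero to $\mathbb Q_p$. Since $\mathrm{tr}_L(K\pi^j)=0$ for $j\notin\mathbb Z$, the claim follows.

Now take $0\ne\chi\in\Delta^\vee$. By Proposition 6.2, $\nu_\chi=\mathrm{tr}_L\circ\lambda$ for a nonzero $\hat L$-linear form $\lambda$ on $\mathfrak g$. By construction $\nu_\chi$ vanishes on $\mathfrak g\cap\ker\delta_{\hat L}$. Apply Proposition 2.2 over $\hat L$, with $\mathrm{tr}_L$ in the role of $\tau$, to $\lambda$ and $\lambda_0$.

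The identity for $\lambda_0$ shows that $\omega\in\hat L\xi^{-1}$, so $\omega$ is $G_L$-invariant. We also obtain a nonzero $\phi\in W^*$ with $\phi=\lambda\omega$ on $\mathfrak g$. For $g\in G_L$, the forms $g\phi$ and $\phi$ agree on the generating space $\mathfrak g$. So $\phi$ is $G_L$-invariant.

Let $\tilde L=L(\mu_{p^\infty})$. The Lie algebra of $\mathrm{Gal}(\tilde L/K)$ has a basis $D_0,D_1$ with $[D_0,D_1]=D_1$. Here $D_0$ spans the Lie algebra of $\mathrm{Gal}(\tilde L/L)$, and $D_0,D_1$ act on $\mathbb Q_p(1)$ by $1,0$. This algebra acts on $(W^*)^{G_{\tilde L}}$. Since $D_0\phi=0$, we have $D_0D_1^j\phi=jD_1^j\phi$.

So for some finite $K'/K$, the span of the $D_1^j\phi$ is a $G_{K'}$-representation that is a successive extension of representations $\mathbb Q_p(j)$ with $j\ge0$. Thus $\phi$ factors through a quotient of $W|_{G_{K'}}$ with weights $\le0$, and therefore kills every $w_i$. This contradicts the fact that $\mathfrak g$ is generating. Hence $\Delta=0$. ∎
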